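\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Uniform boundedness for rational maps]{Uniform boundedness for rational maps, with a bound linear in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
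Looper deduced the Uniform Boundedness Conjecture for polynomials from the $abcd$-conjecture. We deduce it, together with the Dynamical Lang Conjecture, for all rational maps of $\PP^1$ over a number field, from a weak form of the same hypothesis. We then determine the order of growth of the bound. Under Vojta's conjecture, all but finitely many conjugacy classes of degree $d$ maps over a given number field have at most $c_0d$ rational preperiodic points, where $c_0$ is an absolute constant. For non-isotrivial maps over a function field of characteristic zero and genus $g$, we prove the bound $c_0(g+1)^2d$ unconditionally. Linear growth in $d$ is optimal in both cases.
\end{abstract}

\maketitle

\section{Introduction}

A rational map $f:\PP^1\to\PP^1$ of degree $d\ge2$ over a number field $K$ has finitely many $K$-rational preperiodic points, and its canonical height $\hat h_f$ is bounded away from zero on the other $K$-rational points. Both statements are expected to hold uniformly in $f$. For the first, this is the one-dimensional case of a conjecture of Morton and Silverman.

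\begin{conj}[Uniform Boundedness Conjecture \cite{MS}]\label{conj:UBC}
The number of preperiodic points of $f$ in $\PP^1(K)$ is bounded in terms of $d$ and $[K:\QQ]$.
\end{conj}

Looper \cite{Looper} obtained a bound $B(d,K)$ for polynomials, over number fields and function fields of characteristic zero, assuming the $abcd$-conjecture. Unconditional results restrict either the family or the reduction. Zhang \cite{Zhang} treats $z^d+c$ over number fields for $d\ge4$. Over function fields, Doyle and Poonen \cite{DP} treat $z^d+c$, and Ji and Xie \cite{JX} treat any fixed one-parameter family. The bounds of \cite{Benedetto,CTV} depend on the number of places of bad reduction.

We first extend Looper's theorem to all rational maps, and weaken its hypothesis. Write $A(n,\lambda)$ for the assertion that the solutions of $z_1+\dots+z_n=0$ outside a proper Zariski closed set satisfy $h\le\lambda\rad+O(1)$; see \S\ref{subsec:abcd}. The $abcd$-conjecture asserts $A(n,\lambda)$ for all $n\ge3$ and all $\lambda>1$.

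\begin{thm}\label{thm:UBC}
Let $K$ be a number field and let $d\ge2$. Assume that $A(n,\lambda)$ holds for $K$ for one pair $(n,\lambda)$ with $n>20d^3\lambda+2$. Then there is a $B=B(d,K)$ such that every $f\in K(z)$ of degree $d$ has at most $B$ preperiodic points in $\PP^1(K)$.
\end{thm}

Thus any exponent $\lambda=o(n)$ suffices for all degrees at once. The same argument bounds canonical heights from below. Let $h_K(f)$ be the least height of the coefficient vector of a $\PGL_2(K)$-conjugate of $f$.

\begin{thm}\label{thm:Lang}
Under the hypothesis of Theorem \ref{thm:UBC}, there is a $\kappa=\kappa(d,K)>0$ such that
\[\hat h_f(P)\ge\kappa\max\{1,h_K(f)\}\]
for every $f\in K(z)$ of degree $d$ and every non-preperiodic $P\in\PP^1(K)$.
\end{thm}

The moduli height of $f$ and the logarithmic norm of its minimal resultant are both $O_{d,K}(h_K(f)+1)$. Theorem \ref{thm:Lang} therefore gives the full statement of the Dynamical Lang Conjecture \cite[Conjecture 4.98]{ADS}, of which \cite[Theorem 1.2]{Looper} is a weaker form for polynomials.

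Neither Theorem \ref{thm:UBC} nor \cite{Looper} says how the bound grows with $d$, since both depend on the unknown exceptional set. Our next two results give the order of growth. In Theorems \ref{thm:linear}--\ref{thm:gentype}, $c_0$ is an effectively computable absolute constant.

\begin{thm}\label{thm:linear}
Let $K$ be a number field and let $d\ge2$. Assume the hypothesis of Theorem \ref{thm:UBC} and the Bombieri--Lang conjecture for $K$; both follow from Vojta's conjecture for $K$. Then, outside finitely many $\PGL_2(K)$-conjugacy classes, every $f\in K(z)$ of degree $d$ has at most $c_0d$ preperiodic points in $\PP^1(K)$.
\end{thm}

\begin{thm}\label{thm:ff}
Let $K$ be the function field of a smooth projective geometrically connected curve of genus $g$ over a field $k$ of characteristic zero. If $f\in K(z)$ has degree $d\ge2$ and is not $\PGL_2(K)$-conjugate to an element of $k(z)$, then $f$ has at most $c_0(g+1)^2d$ preperiodic points in $\PP^1(K)$.
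\end{thm}

Theorem \ref{thm:ff} is unconditional. In both theorems the dependence on $d$ is optimal up to the constant. Indeed, $tz(z-1)\cdots(z-d+1)$ has at least $d+1$ rational preperiodic points, and its multiplier at $0$ varies with $t$.

The unconditional statement behind Theorem \ref{thm:linear} concerns the portrait moduli spaces studied in \cite{DS}. For $N\ge3$ and a self-map $\sigma$ of $\{1,\dots,N\}$, let $\mathcal P_d(\sigma)$ be the variety over $\QQ$ of tuples $(f,x_1,\dots,x_N)$ such that $\deg f=d$, the $x_i\in\PP^1$ are distinct, $(x_1,x_2,x_3)=(0,1,\infty)$, and $f(x_i)=x_{\sigma(i)}$ for all $i$.

\begin{thm}\label{thm:gentype}
If $N\ge c_0d$, then every irreducible subvariety of $\mathcal P_d(\sigma)_\CC$ of positive dimension is of general type.
\end{thm}

The proof of Theorems \ref{thm:UBC} and \ref{thm:Lang} keeps Looper's plan: differences of small points are supported mostly at the bad places, so a linear relation among products of differences has small radical. We use the Lagrange interpolation identity as the relation. Convexity shows that its height grows linearly with its length. This takes the place of the local analysis of filled Julia sets in \cite{Looper}, which is particular to polynomials.

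For the remaining theorems, we view preperiodic points as sections of a ruled surface. An equidistribution estimate with absolute constants (Proposition \ref{prop:equi}) shows that, once there are more than a large multiple of $d$ sections, almost all of their intersections occur in large clusters. An inequality of Arakelov type (Proposition \ref{prop:arakelov}) forces many small clusters. That inequality is proved by the Hodge-theoretic method of \cite{Faltings,Zuo}, and is related to the Miyaoka--Yau inequalities for arrangements of sections in \cite{Urzua}. Szpiro and Arakelov inequalities were used to bound torsion by Hindry and Silverman \cite{HS} and by Looper and Yap \cite{LY}. Deriving a generic bound from a general type statement follows the model of \cite{CHM}.

Over number fields our results remain conditional. The method does not reach the $abc$-conjecture as sole hypothesis, nor the exponent $2n-5$ conjectured in \cite{BB}. We have not tried to make $c_0$ small.

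\section{Background}

\subsection{Notation}
Let $K$ be a number field. Its absolute values $|\cdot|_v$ extend the standard ones on $\QQ$, and $r_v=[K_v:\QQ_v]/[K:\QQ]$. We write $\|\cdot\|_v$ for the maximum norm and $h$ for the absolute logarithmic height. For a finite place $v$ with residue field $k_v$, put $N_v=\log(\#k_v)/[K:\QQ]$. For $P=[z_1:\dots:z_n]$ with $z_i\in K^*$, let $\rad(P)$ be the sum of $N_v$ over the finite places at which the $|z_i|_v$ are not all equal.

We use the same letter for a point $x\in\PP^1(K)$ and a chosen lift to $K^2$, and write $[x,y]$ for the determinant of two lifts. The \emph{cross-ratio} of $(a,b,c,x)$ is $[a,x][b,c]/([b,x][a,c])$. A map $f$ of degree $d$ is given by a pair $F=(F_0,F_1)$ of coprime binary forms, and $h(f)$ is the height of their coefficient vector. The symbol $\EE$ denotes an average over a finite set.

The usual expressions for $\Res(F)X_i^{2d-1}$ as combinations of $F_0$ and $F_1$ give $dh(x)\le h(f(x))+(2d-1)h(f)+O_d(1)$. By telescoping,
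\begin{equation}\label{eq:hhat}
h(x)\le\hat h_f(x)+O_d(h(f)+1).
\end{equation}

\begin{lem}\label{lem:interp}
A rational map $f$ of degree $d$ is determined by its values at $2d+1$ distinct points $x_i$, and is defined over any field over which the $x_i$ and $f(x_i)$ are rational. Over a number field,
\[h(f)\le\sum_{i=1}^{2d+1}\bigl(dh(x_i)+h(f(x_i))\bigr)+O_d(1).\]
\end{lem}

\begin{proof}
Consider the $2d+1$ linear equations $[G(x_i),f(x_i)]=0$ in the $2d+2$ coefficients of a pair $G$ of forms of degree $d$. For any solution, $G_0F_1-G_1F_0$ has degree $2d$ and $2d+1$ zeros, so $G$ is a scalar multiple of $F$. Hence the coefficients of $F$ are proportional to the signed maximal minors of the system. All three claims follow.
\end{proof}

\subsection{The Diophantine hypotheses}\label{subsec:abcd}
Let $\mathcal H\subset\PP^{n-1}$ be the hyperplane $Z_1+\dots+Z_n=0$.

\begin{definition*}
Let $n\ge3$ and $\lambda\ge1$. We say that $A(n,\lambda)$ holds for $K$ if there are a proper Zariski closed subset $\mathcal Z\subsetneq\mathcal H$ and a constant $c$ such that
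\[h(P)\le\lambda\rad(P)+c\]
for all $P\in\mathcal H(K)\setminus\mathcal Z$ with nonzero coordinates.
\end{definition*}

The Bombieri--Lang conjecture for $K$ states that $K$-points are not Zariski dense in any $K$-variety of general type and positive dimension. By Vojta's conjecture for $K$ we mean \cite[Conjecture 2.3]{Vojta} for $K$-rational points. It implies the $abcd$-conjecture (see \cite[\S2.2]{Looper}), and the case of the zero divisor implies the Bombieri--Lang conjecture.

\subsection{Results from complex geometry}
We use the following facts in \S\S\ref{sec:arakelov}--\ref{sec:proof2}. Here $C$ is a smooth projective complex curve.

\smallskip
\noindent\textbf{(G1)} \cite{HM} Let $p:\mathcal Y\to C$ be a family of stable $n$-pointed rational curves with smooth generic fibre, marked divisor $D$, and classifying map $\iota:C\to\Mbar_{0,n}$. A node has local equation $uv=t^\ell$, and $\ell$ is its \emph{thickness}. Let $\mathcal I$ be the ideal sheaf equal to $(u,v)$ at the nodes and trivial elsewhere. Then
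\[\iota^*\Omega_{\Mbar_{0,n}}=p_*\bigl(\mathcal I\,\omega_{\mathcal Y/C}^{\otimes2}(D)\bigr).\]
If $n\ge6$ is even, then after a finite base change there is an admissible double cover $\rho:\mathcal X\to\mathcal Y$ branched along $D$. Its Hodge bundle $E=(p\rho)_*\omega_{\mathcal X/C}$ has rank $n/2-1$.

\smallskip
\noindent\textbf{(G2)} \cite[Proposition 4.7]{CH} The degree of $E$ is a sum over the nodes of $\mathcal Y$. A node of thickness $\ell$ separating $j$ marked points from the other $n-j$ contributes
\[\frac{\ell\,j(n-j)}{8(n-1)}\quad(j\text{ even}),\qquad\frac{\ell\,(j-1)(n-j-1)}{8(n-1)}\quad(j\text{ odd}).\]

\smallskip
\noindent\textbf{(G3)} The bundle $E$ is nef \cite{Fujita}. A subsheaf of $E$ annihilated by the Kodaira--Spencer map of the Hodge structure has degree at most $0$ \cite{Simpson,Zuo}.

\smallskip
\noindent\textbf{(G4)} Let $Y$ be smooth, projective and not uniruled. Then $K_Y$ is pseudo-effective \cite{BDPP}. Moreover, $\Omega_Y$ is nef on a general complete intersection curve cut out by sufficiently large multiples of any given ample divisor \cite{Miyaoka}.

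\smallskip
\noindent\textbf{(G5)} \cite{BCHM} If $(Y,\Gamma)$ is a projective klt pair and $K_Y+\Gamma$ is big, there is a birational contraction $Y\dashrightarrow Y'$ under which $K_Y+\Gamma$ pushes forward to a nef $\QQ$-Cartier divisor of the same volume.

\section{Differences of small points}\label{sec:diff}

Let $f$ be a map of degree $d\ge2$ over a number field $K$, and put $H=h(f)$. Let $\Sigma$ be the set of finite places where $|\Res(F)|_v<\|F\|_v^{2d}$. The numbers $r_v\log(\|F\|_v^{2d}/|\Res(F)|_v)$ sum to $2dH$. They are nonnegative at finite places and at least $N_v$ on $\Sigma$, and their sum over the infinite places is at least $-O_d(1)$. Therefore
\begin{equation}\label{eq:bad}
\sum_{v\in\Sigma}N_v\le2dH+O_d(1).
\end{equation}
For distinct $x,y\in\PP^1(K)$, put
\[\delta_v(x,y)=\log\frac{\|x\|_v\|y\|_v}{|[x,y]|_v},\qquad\gamma(x,y)=\sum_{v\notin\Sigma,\ v\text{ finite}}r_v\delta_v(x,y).\]
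The next proposition plays the part of \cite[Proposition 5.1]{Looper}. The determinant used to prove it is of the kind introduced in \cite{Baker,Benedetto}.

\begin{prop}\label{prop:good}
Let $\epsilon>0$. There are $N_1$ and $0<\kappa_1\le1$, depending only on $d$ and $\epsilon$, with the following property. If $T\subseteq\PP^1(K)$ is finite, $|T|\ge N_1$, and $\hat h_f\le\kappa_1(H+1)$ on $T$, then the average of $\gamma(x,y)$ over distinct $x,y\in T$ is at most $\epsilon(H+1)$.
\end{prop}

\begin{proof}
Let $G$ be the $k$-th iterate of $F$, and put $D=d^k$, $N_1=m=D^2$ and $\kappa_1=1/D$. Consider the $m$ forms of degree $m-1$
\[X_0^aX_1^{D-1-a}G_0^bG_1^{D-1-b}\qquad(0\le a,b<D).\]
They are linearly independent for any coprime forms $G_0,G_1$ of degree $D$. Indeed, in a relation $\sum_bA_bG_0^bG_1^{D-1-b}=0$ with $\deg A_b=D-1$, the first nonzero $A_b$ would be divisible by $G_0$. Their determinant in the monomial basis is a form of degree $m(D-1)$ in the coefficients of $G$. Since the resultant is irreducible of degree $2D$, this determinant is a constant times $\Res(G)^{D(D-1)/2}$. Taking $G=(X_0^D,X_1^D)$ shows that the constant is $\pm1$.

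Evaluating the forms at distinct $x_1,\dots,x_m\in T$ thus gives a matrix with determinant
\[\Theta=\pm\Res(G)^{D(D-1)/2}\prod_{i<j}[x_i,x_j]\ne0.\]
The quantity
\[(D-1)\sum_i\bigl(\log\|x_i\|_v+\log\|G(x_i)\|_v\bigr)-\log|\Theta|_v\]
does not change when $G$ or the $x_i$ are rescaled. It is nonnegative at finite places and at least $-\log m!$ at infinite places. At a finite place $v\notin\Sigma$ we may scale $G$ to be integral with unit resultant, and the quantity then equals $\sum_{i<j}\delta_v(x_i,x_j)$. By the product formula,
\[\sum_{i<j}\gamma(x_i,x_j)\le(D-1)\sum_i\bigl(h(x_i)+h(f^k(x_i))\bigr)+\log m!.\]
All heights on the right are $O_d(H+1)$, by \eqref{eq:hhat} and the choice of $\kappa_1$. Divide by $\binom m2$ and average over the $m$-element subsets of $T$. The average of $\gamma$ is then $O_d((H+1)/D)$, and it remains to take $k$ large.
\end{proof}

\section{Proof of Theorems \ref{thm:UBC} and \ref{thm:Lang}}\label{sec:proof1}

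Let $T\subseteq\PP^1(K)$ have $N\ge4$ elements. Write $\chi(T)$ for the average height of the cross-ratio of an ordered quadruple of distinct points of $T$. Call $T$ \emph{almost invariant} if $f(x)\in T$ for all but at most one $x\in T$.

\begin{lem}\label{lem:chi}
If $T$ is almost invariant and $N\ge2d+2$, then
\[\chi(T)\ge\Bigl(1-\frac1N\Bigr)\frac{h_K(f)}{5d^2}-O_d(1).\]
\end{lem}

\begin{proof}
By averaging, we may move three points of $T$ to $0,\infty,1$ by an element of $\PGL_2(K)$ so that, in the new coordinate, $\sum_{x\in T}h(x)\le N\chi(T)$. Since $f$ is at most $d$-to-one, the sum of $dh(x)+h(f(x))$ over $T\cap f^{-1}(T)$ is at most $2dN\chi(T)$. This set has at least $N-1$ elements. Apply Lemma \ref{lem:interp} to the $2d+1$ elements giving the smallest terms, and note that $2d(2d+1)\le5d^2$.
\end{proof}

For $n\ge3$ and distinct points $y,x_1,\dots,x_n\in\PP^1$, define
\[u_i=\frac{[x_i,y]^{n-2}}{\prod_{j\ne i}[x_i,x_j]},\qquad u=[u_1:\dots:u_n].\]
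Changing a lift multiplies all the $u_i$ by the same factor, so $u$ is well defined. Lagrange interpolation gives $\sum_iq(x_i)/\prod_{j\ne i}(x_i-x_j)=0$ for every polynomial $q$ of degree at most $n-2$. Taking $q(z)=(z-y)^{n-2}$ shows that $u\in\mathcal H$.

\begin{lem}\label{lem:u}
Let $N>n$, and let $(y,x_1,\dots,x_n)$ range over the tuples of distinct points of $T$.
\begin{enumerate}
\item[(i)] If $\mathcal Z\subsetneq\mathcal H$ is Zariski closed, the proportion of tuples with $u\in\mathcal Z$ is $O_{n,\mathcal Z}(1/N)$.
\item[(ii)] We have $\EE\,h(u)\ge\frac{n-2}2\chi(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $y=\infty$ and $x_1=0$, and regard $x_2,\dots,x_n$ as indeterminates, ordered lexicographically with $x_n$ largest. For $i\ge2$, the leading monomial of the polynomial $1/u_i$ is $x_i^{i-1}x_{i+1}\cdots x_n$. These monomials are multiplicatively independent, so $u_2,\dots,u_n$ are algebraically independent. Thus $u:(\PP^1)^{n+1}\dashrightarrow\mathcal H$ is dominant. The tuples in question are therefore zeros of a fixed nonzero multihomogeneous polynomial, and such a polynomial has $O(N^n)$ zeros in $T^{n+1}$.

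(ii) For a finitely supported real vector $a=(a_v)$ indexed by the places of $K$, put $\|a\|=\frac12\sum_vr_v|a_v|$. The product formula gives $h(\alpha)=\|(\log|\alpha|_v)_v\|$ for $\alpha\in K^*$. Fix $x_1,x_2$. For $z\in T'=T\setminus\{x_1,x_2\}$, set
\[\phi(z)=\bigl(\log|[x_1,z]/[x_2,z]|_v\bigr)_v,\]
and let $\bar\phi$ be the mean of $\phi$ on $T'$. Then
\[h(u)\ge h(u_1/u_2)=\Bigl\|\sum_{j=3}^n\bigl(\phi(y)-\phi(x_j)\bigr)\Bigr\|.\]
For fixed $y$, each $x_j$ with $j\ge3$ is uniformly distributed on $T'\setminus\{y\}$, so $\phi(y)-\phi(x_j)$ has mean $\frac{N-2}{N-3}(\phi(y)-\bar\phi)$. By convexity of the norm, the average of $h(u)$ over $x_3,\dots,x_n$ is at least $(n-2)\|\phi(y)-\bar\phi\|$. By the triangle inequality,
\[2\,\EE_y\|\phi(y)-\bar\phi\|\ge\EE_{y\ne y'}\|\phi(y)-\phi(y')\|.\]
The last norm is the height of the cross-ratio of $(x_1,x_2,y',y)$. Now average over $x_1,x_2$.
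\end{proof}

\begin{thm}\label{thm:combined}
Under the hypothesis of Theorem \ref{thm:UBC}, there are $B$ and $\kappa_1>0$ such that, for every $f\in K(z)$ of degree $d$, every finite almost invariant set $T\subseteq\PP^1(K)$ on which $\hat h_f\le\kappa_1(h_K(f)+1)$ has at most $B$ elements.
\end{thm}

\begin{proof}
Conjugate so that $H=h(f)=h_K(f)$. Implied constants may depend on $d$ and on the data in $A(n,\lambda)$, but not on $f$, $T$ or $\epsilon$. Given $\epsilon>0$, take $N_1,\kappa_1$ from Proposition \ref{prop:good}, and suppose that $N=|T|\ge\max\{N_1,n+1\}$.

Let $v\notin\Sigma$ be a finite place. If $\delta_v$ vanishes on all pairs from $y,x_1,\dots,x_n$, then the $|u_i|_v$ are all equal. Otherwise $r_v\delta_v\ge N_v$ for some pair. So \eqref{eq:bad} and Proposition \ref{prop:good} give
\[\EE\rad(u)\le2dH+\tbinom{n+1}2\epsilon(H+1)+O(1).\]
We apply $A(n,\lambda)$ when $u\notin\mathcal Z$. For the other tuples we use Lemma \ref{lem:u}(i) and the bound $h(u)=O(H+1)$, which follows from \eqref{eq:hhat}. This yields
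\[\EE\,h(u)\le2d\lambda H+O\bigl((\epsilon+1/N)(H+1)\bigr)+O(1).\]
Comparing with Lemmas \ref{lem:chi} and \ref{lem:u}(ii), we find
\begin{equation}\label{eq:final}
\Bigl(\frac{n-2}{10d^2}-2d\lambda\Bigr)H\le O\bigl((\epsilon+1/N)(H+1)\bigr)+O(1).
\end{equation}
The coefficient on the left is positive by hypothesis. Fix a sufficiently small $\epsilon$. Then either $N$ or $H$ is bounded. In the second case the points of $T$ have bounded height by \eqref{eq:hhat}, and Northcott's theorem bounds $N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:UBC} and \ref{thm:Lang}]
For Theorem \ref{thm:UBC}, apply Theorem \ref{thm:combined} to the set of $K$-rational preperiodic points. If $P$ is not preperiodic, then $\{P,f(P),\dots,f^B(P)\}$ is almost invariant and has $B+1$ elements. Hence $d^B\hat h_f(P)>\kappa_1(h_K(f)+1)$, which proves Theorem \ref{thm:Lang}.
\end{proof}

\section{Quantitative equidistribution on a ruled surface}\label{sec:equi}

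From now on, $C$ is a smooth projective complex curve, $L=\CC(C)$, and $f\in L(z)$ has degree $d\ge2$. We fix a finite set $T\subseteq\PP^1(L)$ with $f(T)\subseteq T$ and $N=|T|\ge3$. All implied constants in the rest of the paper are absolute.

Let $S\to C$ be a $\PP^1$-bundle with generic fibre $\PP^1_L$. We identify points of $\PP^1(L)$ with sections of $S$. Let $F$ now denote the class of a fibre, and let $\xi$ be the rational numerical class with $\xi\cdot F=1$ and $\xi^2=0$. A section $x$ has class $\xi+s(x)F$, where $s(x)=\xi\cdot x=x^2/2\in\frac12\ZZ$. Hence $x\cdot y=s(x)+s(y)$.

The letter $e$ ranges over the points of $S$ and the points infinitely near to them. We write $e\in x$ if the strict transform of $x$ passes through $e$. For a nonempty $U\subseteq T$, put
\[j_e(U)=\#\{x\in U:e\in x\},\qquad p_e(U)=j_e(U)/|U|.\]
We omit $U$ from the notation when $U=T$. For distinct sections, $x\cdot y$ is the number of $e$ lying on both. Therefore
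\begin{equation}\label{eq:noether}
\sum_ej_e(U)\bigl(j_e(U)-1\bigr)=2(|U|-1)\sum_{x\in U}s(x).
\end{equation}
In particular $\sum_{x\in T}x^2\ge0$, and we choose $S$ to minimize this integer. The elementary transformation at a point $e\in S$ changes it by $N-2j_e$. As $j_e$ cannot increase on passing to an infinitely near point, we obtain
\begin{equation}\label{eq:half}
p_e\le\tfrac12\quad\text{for all }e.
\end{equation}

Blow up finitely many points $e$ so that $f:S\dashrightarrow S$ becomes a morphism $\tilde f:\tilde S\to S$ over $C$. Let $E_e$ be the total transform of the exceptional curve over $e$. The cycle $\tilde f_*E_e$ is effective and vertical, so it has class $m_eF$ for an integer $m_e\ge0$. Put $m_e=0$ if $e$ is not blown up, and set
\[\mu_e=\frac{m_e}d,\qquad Q=\sum_e\mu_e^2,\qquad W=\sum_e\mu_e,\qquad V(x)=\sum_{e\in x}\mu_e.\]
Every nonzero $\mu_e$ is at least $1/d$, so $W\le dQ$. We have $\tilde f^*\xi\equiv d\xi+bF-\sum m_eE_e$ for some $b$, and $(\tilde f^*\xi)^2=0$ forces $b=dQ/2$. Intersecting with the strict transform of a section gives
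\begin{equation}\label{eq:functional}
s(x)=V(x)-\frac Q2+\frac{s(f(x))}d.
\end{equation}

The set $f(T)$ may be much smaller than $T$. To control the last term in \eqref{eq:functional}, we show that few points have large $s$.

\begin{lem}\label{lem:few}
We have $\sum_{y\in T}\max\{0,s(y)-6Q\}\le2W$.
\end{lem}

\begin{proof}
Applying \eqref{eq:functional} at a point of $T$ where $s$ is largest gives $s\le2W$ on $T$. A second application gives $s(x)\le V(x)+2W/d\le V(x)+2Q$ on $T$.

Let $U=\{y\in T:s(y)>6Q\}$ and $n=|U|$. The case $n\le1$ follows from $s\le2W$. If $n\ge2$, let $\bar s$ be the mean of $s$ on $U$. By Cauchy--Schwarz and \eqref{eq:noether},
\[\sum_{x\in U}V(x)\le W+\sum_e\mu_e\max\{0,j_e(U)-1\}\le W+n\sqrt{2Q\bar s}\le W+nQ+\frac{n\bar s}2.\]
Hence $n\bar s\le3nQ+W+n\bar s/2$, that is, $n(\bar s-6Q)\le2W$.
\end{proof}

Define the \emph{discrepancy} of $U\subseteq T$ by
\[\Delta(U)={\sum_e}'\bigl(p_e(U)-\mu_e\bigr)^2,\]
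where the prime restricts the sum to the finitely many $e$ with $\mu_e>0$ or $j_e(U)\ge2$.

\begin{prop}\label{prop:equi}
If $U\subseteq T$ and $|U|\ge d$, then
\[\Delta(U)\le\frac{24Q}d+\frac{11W}{|U|}.\]
\end{prop}

\begin{proof}
Write $n=|U|$ and $q_e=p_e(U)$, and let $\bar s,\bar V$ be the means of $s,V$ on $U$. Then $\sum'q_e\mu_e=\bar V$, and \eqref{eq:noether} gives $\sum'(q_e^2-q_e/n)\le2\bar s$. By \eqref{eq:functional}, Lemma \ref{lem:few}, and the fact that $f$ is at most $d$-to-one,
\[\Delta(U)-{\sum_e}'\frac{q_e}n\le2\bar s-2\bar V+Q=\frac2{dn}\sum_{x\in U}s(f(x))\le\frac{12Q}d+\frac{4W}n.\]
If $\mu_e=0$ and $j_e(U)\ge2$, then $q_e/n\le q_e^2/2$. If $\mu_e>0$, then $1/n\le\mu_e$, and
\[\frac{q_e}n\le\frac{\mu_e}n+\frac{(q_e-\mu_e)^2}2+\frac1{2n^2}\le\frac{(q_e-\mu_e)^2}2+\frac{3\mu_e}{2n}.\]
Thus $\sum'q_e/n\le\Delta(U)/2+3W/(2n)$, and the result follows.
\end{proof}

\section{An inequality of Arakelov type}\label{sec:arakelov}

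This section does not involve $f$. After ordering $T$, we have a classifying map $\iota:C\to\Mbar_{0,N}$.

\begin{definition*}
We say that $T$ is \emph{$\tau$-bounded} if the map $\iota^*\Omega_{\Mbar_{0,N}}\to\Omega_C$ factors through a nef vector bundle $\mathcal V$ on $C$ of degree $\tau$.
\end{definition*}

If $C$ has genus $g\ge1$, then $T$ is $(2g-2)$-bounded, with $\mathcal V=\Omega_C$. For Theorem \ref{thm:gentype}, the bundle $\mathcal V$ will be the restriction to $C$ of the cotangent bundle of a larger variety. The forgetful morphisms show that subsets of a $\tau$-bounded set with at least three elements are $\tau$-bounded. Put
\[\psi_n(j)=\frac{(j-1)(n-j-1)}{n-1}-8\quad\text{for }2\le j\le n-2,\]
and $\psi_n(j)=0$ for all other $j$.

\begin{prop}\label{prop:arakelov}
If $T$ is $\tau$-bounded and $U\subseteq T$ has even cardinality $n\ge6$, then
\[\sum_e\psi_n(j_e(U))\le4n\tau.\]
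\end{prop}

\begin{proof}
Let $p:\mathcal Y\to C$ be the stable model of $(\PP^1_L,U)$. Over a point of $C$, the points $e$ lying on local sections correspond to the edges of the Bruhat--Tits tree. The dual graph of the fibre of $\mathcal Y$, with thicknesses as lengths, consists of those edges having at least two points of $U$ on each side. So the sum in question is $\sum_\nu\ell_\nu\psi_n(j_\nu)$, where $\nu$ runs over the nodes of $\mathcal Y$, and $\nu$ has thickness $\ell_\nu$ and separates $j_\nu$ points from the rest. A finite base change multiplies this sum and $\tau$ by its degree. We may therefore assume that the double cover $\rho:\mathcal X\to\mathcal Y$ of (G1) exists.

Let $\mathcal L$ be the anti-invariant part of $\rho_*\omega_{\mathcal X/C}$, so that $E=p_*\mathcal L$. We claim that $\mathcal L/\mathcal{IL}$ has length at most $\ell$ at a node $uv=t^\ell$. If $\rho$ is \'etale there, then $\mathcal L$ is invertible and the claim is clear. Otherwise $\mathcal X$ has local equation $\alpha\beta=t^{\ell/2}$, with $u=\alpha^2$ and $v=\beta^2$. In the trivialization $d\alpha/\alpha$, the sheaf $\mathcal L$ is generated by $\alpha$ and $\beta$. The claim then follows from $t^{\ell/2}\alpha=u\beta$ and $t^{\ell/2}\beta=v\alpha$. By (G2), the subsheaf $E'=p_*(\mathcal{IL})$ of $E$ thus satisfies
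\begin{equation}\label{eq:Eprime}
\deg E'\ge\deg E-\sum_\nu\ell_\nu\ge\frac18\sum_\nu\ell_\nu\psi_n(j_\nu).
\end{equation}

The product of two sections of $\mathcal L$ descends to a section of $\omega_{\mathcal Y/C}^{\otimes2}(D)$. By (G1), multiplication therefore gives maps
\[E'\otimes E\longrightarrow\iota^*\Omega_{\Mbar_{0,n}}\longrightarrow\mathcal V\longrightarrow\Omega_C,\]
where $\iota$ is now the classifying map of $U$. The codifferential of the period map is multiplication of forms, so the composite is the Kodaira--Spencer pairing up to a nonzero constant.

Since $E$ and $\mathcal V$ are nef, every subsheaf of $E^\vee\otimes\mathcal V$ has slope at most $\deg\mathcal V=\tau$. Suppose that the maximal destabilizing subsheaf of $E'$ had slope greater than $\tau\ge0$. It would then map to zero in $E^\vee\otimes\mathcal V$, and hence in $E^\vee\otimes\Omega_C$. This contradicts (G3). Therefore $\deg E'\le(n/2-1)\tau$, and \eqref{eq:Eprime} completes the proof.
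\end{proof}

We now apply this inequality to random subsets of $T$. For real $t\ge1$, put
\[M(t)=\sum_{j_e\ge2,\ p_e\ge1/t}p_e,\qquad\Lambda(t)=\sum_{j_e\ge2,\ p_e<1/t}p_e^2,\qquad X=\sum_{j_e\ge2}p_e^2,\]
and
\[\Phi(t)=M(t)+t\Lambda(t)=\sum_{j_e\ge2}\min\{p_e,tp_e^2\}.\]

\begin{cor}\label{cor:growth}
If $T$ is $\tau$-bounded and $1\le t\le N/38$, then
\begin{align}
M(t)&\le608\,t\Lambda(t)+16\tau,\label{eq:M}\\
\Phi(t)-16\tau&\ge t^{1/609}(X-16\tau).\label{eq:growth}
\end{align}
\end{cor}

\begin{proof}
Choose an even integer $n$ with $36t\le n\le38t$, and average over the $n$-element subsets $U$ of $T$. Fix $e$ with $j_e\ge2$, and write $j=j_e(U)$. Then
\[\EE\,j(n-j)\ge n(n-1)p_e(1-p_e),\qquad\EE\,j(j-1)\le n^2p_e^2.\]
For all $0\le j\le n$ we have both $\psi_n(j)\ge j(n-j)/(n-1)-9$ and $\psi_n(j)\ge-4j(j-1)$. If $p_e\ge1/t$, the first bound and \eqref{eq:half} give $\EE\psi_n(j)\ge np_e/2-9\ge np_e/4$. Otherwise the second gives $\EE\psi_n(j)\ge-4n^2p_e^2$. Proposition \ref{prop:arakelov} now yields
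\[\tfrac14nM(t)-4n^2\Lambda(t)\le4n\tau,\]
which implies \eqref{eq:M}.

The function $\Phi$ is continuous and piecewise linear, with right derivative $\Lambda$ and with $\Phi(1)=X$. By \eqref{eq:M} we have $\Phi(t)-16\tau\le609\,t\Lambda(t)$. Hence $t^{-1/609}(\Phi(t)-16\tau)$ is nondecreasing on $[1,N/38]$, which proves \eqref{eq:growth}.
\end{proof}

\section{Proof of Theorems \ref{thm:linear}, \ref{thm:ff} and \ref{thm:gentype}}\label{sec:proof2}

All three theorems come from the following statement.

\begin{thm}\label{thm:curve}
There is an absolute constant $c_1$ with the following property. Let $f\in L(z)$ have degree $d\ge2$, and let $T\subseteq\PP^1(L)$ be a $\tau$-bounded set of $N$ points with $f(T)\subseteq T$.
\begin{enumerate}
\item[(i)] If $N\ge c_1d$, every cross-ratio of four distinct points of $T$ has degree at most $32N^2\tau$ as a function on $C$.
\item[(ii)] If $N\ge c_1(\tau+1)^2d$, all these cross-ratios are constant.
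\end{enumerate}
\end{thm}

\begin{proof}
The cross-ratio of $(a,b,c,x)$ has at most $a\cdot x+b\cdot c\le\sum_ej_e(j_e-1)\le N^2X$ zeros. So it suffices to prove $X\le32\tau$ in case (i) and $X=0$ in case (ii).

Let $c$ be a large absolute constant, and take $c_1=c^2$. Put $R=c$ in case (i) and $R=c(\tau+1)$ in case (ii). The first iterate of $f$ of degree at least $R$ has degree at most $Rd$, and it maps $T$ into $T$. Replacing $f$ by this iterate, we may assume that
\[d\ge R\qquad\text{and}\qquad\theta:=N/d\ge R.\]

(i) Write $M=M(2d)$, $\Lambda=\Lambda(2d)$ and $\Delta=\Delta(T)$. We claim that
\begin{equation}\label{eq:compare}
\Lambda\le\Delta,\qquad W\le2M+4d\Delta,\qquad Q\le4X+4\Delta,\qquad X\le2Q+2\Delta.
\end{equation}
If $p_e<1/(2d)$, then $|p_e-\mu_e|\ge p_e$ because $\mu_e\in\frac1d\ZZ$. This gives the first inequality. Next suppose $\mu_e>0$. If $p_e\ge\mu_e/2$, then $p_e\ge1/(2d)$ and $j_e\ge2$, so $e$ contributes to both $M$ and $X$. Otherwise $\mu_e^2\le4(p_e-\mu_e)^2$, and we also have $\mu_e\le d\mu_e^2$. This gives the second and third inequalities. The fourth follows from $p_e^2\le2\mu_e^2+2(p_e-\mu_e)^2$.

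By \eqref{eq:M} and \eqref{eq:compare}, each of $M$, $W$ and $\Phi(2d)$ is $O(d\Delta+\tau)$. Proposition \ref{prop:equi} then gives
\[d\Delta\le24Q+\frac{11W}\theta=O\Bigl(X+\Delta+\frac{d\Delta+\tau}\theta\Bigr).\]
For large $c$ the terms in $\Delta$ on the right can be absorbed, leaving $d\Delta=O(X+\tau)$. Hence $\Phi(2d)=O(X+\tau)$. If $X>32\tau$, then \eqref{eq:growth} gives $(2d)^{1/609}X=O(X)$, which is false for large $c$. Thus $X\le32\tau$, proving (i). We have also shown that
\begin{equation}\label{eq:alltau}
d\Lambda,\ M,\ W,\ Q=O(\tau).
\end{equation}

(ii) By Proposition \ref{prop:equi} and \eqref{eq:alltau}, every $d$-element subset $U\subseteq T$ has $\Delta(U)=O(\tau/d)$. So $\Delta(U)<1/4$ for large $c$. Suppose that $j_e\ge d$ for some $e$. Taking for $U$ a set of $d$ sections through $e$ gives $\mu_e>1/2$. By \eqref{eq:half} we can also take $d$ sections avoiding $e$, and this gives $\mu_e<1/2$. This contradiction shows that $p_e<1/\theta$ for all $e$. Consequently
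\[X\le\Lambda+M/\theta=O(\tau/R),\]
and $X\le1/4$ for large $c$.

By \eqref{eq:noether}, we now have $\sum_{x\in T}s(x)\le NX/2\le N/8$. If $s(x_0)<0$ for some $x_0\in T$, then $s(y)\ge-s(x_0)\ge1/2$ for all other $y\in T$. The sum would then be at least $(N-2)/2$, which is too large. So $s\ge0$ on $T$, and the set $U=\{x\in T:s(x)=0\}$ has at least $N/2$ elements. Its sections are pairwise disjoint, so $p_e(U)\le2/N\le\mu_e/2$ whenever $\mu_e>0$. Proposition \ref{prop:equi} and $W\le dQ$ give
\[Q\le4\Delta(U)\le\Bigl(\frac{96}d+\frac{88}\theta\Bigr)Q.\]
Thus $Q=W=0$. Then $\Delta=0$ by Proposition \ref{prop:equi}, and $X=0$ by \eqref{eq:compare}.
\end{proof}

We take $c_0=4c_1$.

\begin{proof}[Proof of Theorem \ref{thm:ff}]
Suppose the bound fails. A finite union of orbits gives a finite set $T\subseteq\PP^1(K)$ with $f(T)\subseteq T$ and $|T|>c_0(g+1)^2d$. Conjugate over $K$ so that $0,1,\infty\in T$. The curve, the map and $T$ are defined over a finitely generated subfield of $k$, which we embed in $\CC$. If $g=0$, pass to a double cover of genus one.

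The set $T$ is now $\tau$-bounded with $\tau=\max\{0,2g-2\}$, and $\tau+1\le2(g+1)$. By Theorem \ref{thm:curve}(ii), all points of $T$ are constant. Hence $T\subseteq\PP^1(k)$, and Lemma \ref{lem:interp} gives $f\in k(z)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gentype}]
Let $Y$ be a smooth projective model of the subvariety on which the map to $\Mbar_{0,N}$ is a morphism, and let $m=\dim Y$. Let $A$ be the pullback of $\mathcal O(1,\dots,1)$ under $(x_4,\dots,x_N):Y\to(\PP^1)^{N-3}$. This morphism is generically injective by Lemma \ref{lem:interp}, so $A$ is big and base point free.

A curve $C\to Y$ through a general point gives a map of degree $d$ over $\CC(C)$ and an invariant set $T$ of $N$ points. If $Y$ were uniruled, a genus one cover of a rational curve through a general point would contradict Theorem \ref{thm:curve}(i) with $\tau=0$. Hence (G4) applies to $Y$.

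Let $\tilde Y\to Y$ be a birational morphism with $\tilde Y$ smooth and projective, and write $A$ also for its pullback. Let $P$ be ample on $\tilde Y$, and let $C$ be a general complete intersection curve of large multiples of $P$. (If $m=1$, take $C=\tilde Y$.) By (G4), the bundle $\Omega_{\tilde Y}|_C$ is nef, so $T$ is $(K_{\tilde Y}\cdot C)$-bounded. With $b=32N^3$, Theorem \ref{thm:curve}(i) gives
\begin{equation}\label{eq:KA}
A\cdot P^{m-1}\le b\,K_{\tilde Y}\cdot P^{m-1}.
\end{equation}
By continuity, \eqref{eq:KA} holds for every nef class $P$ on every such $\tilde Y$.

Let $0<\epsilon<1$ be rational. The divisor $K_Y+\epsilon A$ is big by (G4). Choose $\Gamma\sim_\QQ\epsilon A$ with $(Y,\Gamma)$ klt, and let $Y\dashrightarrow Y'$ be as in (G5). Take for $\tilde Y$ a common resolution, and for $P$ the pullback of the resulting nef divisor on $Y'$. Divisors exceptional over $Y$ are exceptional over $Y'$, so $K_{\tilde Y}+\epsilon A$ and $P$ have the same pushforward to $Y'$, up to $\QQ$-linear equivalence. The projection formula, \eqref{eq:KA} and the Khovanskii--Teissier inequality give
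\[P^m=(K_{\tilde Y}+\epsilon A)\cdot P^{m-1}\ge\frac1b\,A\cdot P^{m-1}\ge\frac1b\,(A^m)^{1/m}(P^m)^{(m-1)/m}.\]
Since $P^m=\vol(K_Y+\epsilon A)>0$, we obtain $\vol(K_Y+\epsilon A)\ge A^m/b^m$. Letting $\epsilon\to0$ and using continuity of the volume, we conclude that $K_Y$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $B$ be as in Theorem \ref{thm:UBC}. A map with more than $c_0d$ preperiodic points in $\PP^1(K)$ is conjugate over $K$ to the first entry of a point of $\mathcal P_d(\sigma)(K)$, for some $\sigma$ with $c_0d<N\le B$. There are finitely many such $\sigma$, so it suffices to show that each set $\mathcal P_d(\sigma)(K)$ is finite.

Every geometric component of the Zariski closure of this set has a dense set of $K$-points, and is therefore defined over $K$. A component of positive dimension would be of general type by Theorem \ref{thm:gentype}, contrary to the Bombieri--Lang conjecture.
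\end{proof}

\end{document}
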